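# The Coxeter groups whose spherical subword complexes are all polytopal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li proved that double root free spherical subword complexes are polytopal in every Coxeter group. We determine exactly the groups in which this hypothesis can be dropped: all spherical subword complexes of $W$ are polytopal if and only if $W$ has no parabolic subgroup of type $A_3$, $B_3$ or $H_3$. In particular, the polytopality question of Knutson and Miller has a negative answer, and Jonsson's conjecture on multiassociahedra is false.

## 1. Introduction

Let $(W,S)$ be a Coxeter system and $Q$ a word in $S$, with Demazure product $\delta(Q)$. Call a set of positions of $Q$ *sufficient* if the corresponding subword contains a reduced word for $\delta(Q)$. The complements of the sufficient sets form the spherical subword complex $\Delta(Q)$. We call $Q$ *polytopal* if $\Delta(Q)$ is the boundary complex of a simplicial polytope, allowing the complex $\{\emptyset\}$.

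Knutson and Miller proved that $\Delta(Q)$ is a sphere of dimension $|Q|-\ell(\delta(Q))-1$, and asked whether every word is polytopal [KM, Corollary 3.8 and Question 6.4].

### Previous results

- Polytopality is known in rank at most two [CLS], and for root independent words in finite groups [PS].
- A word $Q$ is *double root free* if every subword with ordinary product $\delta(Q)$ is reduced. Bossinger, Gorsky and Simental [BGS] proved that such words are polytopal in finite Weyl groups. Li [Li] proved this in all Coxeter groups.
- The multiassociahedron $\Delta_{n,k}$, whose facets are the $k$-triangulations of an $n$-gon, is a spherical subword complex of type $A_{n-2k-1}$. Jonsson conjectured that it is polytopal. This is known for $k=1$, for $n\le 2k+3$, and for $n\le10$; see Crespo Ruiz and Santos [CRS] for the latest cases and the history.
- All spherical subword complexes of type $A_3$ are realized by complete simplicial fans [BCL].

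To our knowledge, no non-polytopal example was known.

### New results

**Theorem A.** *Every word in $S$ is polytopal if and only if $W$ has no standard parabolic subgroup of type $A_3$, $B_3$ or $H_3$.*

Thus the conclusion of Li's theorem holds for all words in every infinite group of rank three, including $\widetilde A_2$, $\widetilde C_2$ and $\widetilde G_2$. It also holds for all words whenever $m_{st}\ge3$ for all $s\ne t$. The "only if" direction is the following statement.

**Theorem B.** *In types $A_3$, $B_3$ and $H_3$, the word $(s_1s_2s_3)^k$ is non-polytopal for all sufficiently large $k$.*

**Corollary C.** *There is an absolute constant $k_0$ such that, for $k\ge k_0$, the $k$-th multi-cluster complex of every irreducible finite Coxeter group of rank at least three is non-polytopal. In particular, for $k\ge k_0$, the multiassociahedron $\Delta_{n,k}$ is polytopal if and only if $n\le2k+3$.*

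The proof uses compactness, and we do not give a numerical value for $k_0$.

The "if" direction of Theorem A rests on a construction valid in every Coxeter group.

**Theorem D.** *Let $3\le m=m_{st}<\infty$, and let $R=r_1\cdots r_m$ be an alternating word in $s,t$. Let $A,B$ be words such that*
$$\delta(A\,r_1\cdots r_{m-2}\,B)\ne\delta(ARB).$$
*If $ARB$ is polytopal, then so is $AXB$, for every word $X$ in $s,t$ with $\delta(AXB)=\delta(ARB)$.*

Applied repeatedly to double root free words, Theorem D also extends Li's theorem in the groups excluded by Theorem A.

Several ingredients come from earlier work. Gale duality was applied to subword complexes in [BCL], cyclic polytopes in [CLS], and local moves on words in [G]. The principle that Ramsey-homogeneous sequences grow very fast in one direction appears in [BM] and [P].

## 2. Preliminaries

For Coxeter groups we follow [BB]. We write $D(w)$ for the right descent set of $w$, and $w_{st}$ for the longest element of a finite subgroup $W_{\{s,t\}}$. Roots are taken in the standard geometric representation, with $(\alpha_s,\alpha_t)=-c_{st}$ and $c_{st}=\cos(\pi/m_{st})$. The element $\delta(AXB)$ depends on $X$ only through $\delta(X)$, and it is monotone in $\delta(X)$ for the Bruhat order.

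The following facts are immediate from the definitions.

- **(S1)** Exchanging adjacent commuting letters does not change $\Delta(Q)$, up to isomorphism. We write $\equiv$ for the resulting equivalence of words.
- **(S2)** If $Q'$ is a subword of $Q$ with $\delta(Q')=\delta(Q)$, then $\Delta(Q')$ is a link in $\Delta(Q)$. So $Q'$ is polytopal if $Q$ is.
- **(S3)** If $s\notin D(\delta(Q))$ and $k\ge1$, then $\Delta(Qs^k)$ is the join of $\Delta(Q)$ with the boundary of a $(k-1)$-simplex. So $Qs^k$ is polytopal if $Q$ is, and $\Delta(Qs)=\Delta(Q)$.

**Lemma 2.1 (Gale duality).** *Let $N=\ell(\delta(Q))\ge1$. Then $Q$ is polytopal if and only if there is a linear subspace $L\subseteq\mathbb R^{|Q|}$ of codimension at most $N-1$ such that $L$ contains a nonzero nonnegative vector, and the support of every such vector is sufficient. In that case every sufficient set is such a support.*

*Proof.* Put $d=|Q|-N$. Given $L$, let $P=\{x\in L:x\ge0,\ \sum x_j=1\}$. This nonempty polytope is cut out of the orthant by at most $N$ equations, so each vertex has at most $N$ nonzero coordinates. By sufficiency it has exactly $N$. Hence $P$ is simple of dimension $d$, and the zero sets of its points form the boundary complex of its polar. This is a $(d-1)$-sphere contained in the $(d-1)$-sphere $\Delta(Q)$, so the two are equal.

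Conversely, let $\Delta(Q)$ be dual to a simple $d$-polytope $P$. If $j$ is a vertex of $\Delta(Q)$, let $f_j\ge0$ be the corresponding facet inequality. Otherwise put $f_j=1$. Let $L$ be the span of the vectors $(f_j(p))_j$ for $p\in P$. It has dimension $d+1$, and its nonnegative part is the cone over $P$. ∎

**Lemma 2.2.** *If $d\in W_{S\setminus\{u\}}$ involves a generator that does not commute with $u$, then $\ell(udu)=\ell(d)+2$.*

*Proof.* For a reduced word $d=t_1\cdots t_k$ we have
$$d\alpha_u=\alpha_u+\sum_i2c_{ut_i}\,t_1\cdots t_{i-1}\alpha_{t_i}.$$
This is a positive root different from $\alpha_u$, so $ud\alpha_u>0$. Thus $\ell(udu)=\ell(ud)+1=\ell(d)+2$. ∎

A finite family of vectors over an ordered field is *positively dependent* if it has a nonzero linear relation with nonnegative coefficients. A minimal such family is a *positive circuit*. Equivalently, its space of relations is spanned by one strictly positive relation. So a positive circuit of size $r$ spans a space of dimension $r-1$. Every nonnegative relation is a sum of nonnegative relations supported on positive circuits.

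## 3. Proof of Theorem B

Let $W$ have type $A_3$, $B_3$ or $H_3$. Put $N=\ell(w_0)$, and let $m$ be the largest $m_{st}$, so that
$$(N,m)=(6,3),\quad(9,4),\quad(15,5).$$
Suppose that $(s_1s_2s_3)^k$ is polytopal for arbitrarily large $k$.

We first extract an infinite homogeneous Gale configuration. We then pass to a limit that degenerates in only one half of the word. Finally, we show that no such limit exists.

### 3.1 A homogeneous configuration

Colour $\mathbb Q$ by $S$ so that every colour is dense. A finite subset of $\mathbb Q$, read in increasing order, *spells* a word. A *symmetry* is a permutation of $\mathbb Q$ preserving order and colours. By the back-and-forth argument, any two sets spelling the same word are related by a symmetry.

**Lemma 3.1.** *There are an ordered field $K$ and vectors $v_p\in K^{N-1}$, for $p\in\mathbb Q$, with the following properties.*

- **(H1)** *The positive circuits are exactly the sets spelling reduced words for $w_0$.*
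- **(H2)** *Each symmetry $\sigma$ induces an automorphism of the ordered field $K$ which, applied coordinatewise, sends $v_p$ to $v_{\sigma p}$.*

*Proof.* Write the subspace of Lemma 2.1 as the space of relations among vectors in $\mathbb R^{N-1}$. This gives arbitrarily long sequences of triples $(v_{i,s})_{s\in S}$ with the following property. For $i_1<\dots<i_r$, the vectors $v_{i_1,t_1},\dots,v_{i_r,t_r}$ are positively dependent if and only if $\delta(t_1\cdots t_r)=w_0$. Each of these conditions is first-order in the language of ordered fields.

By Ramsey's theorem, given finitely many formulas, there are arbitrarily long subsequences on whose increasing tuples each formula has constant truth value. By compactness, some ordered field contains an order-indiscernible sequence of triples, indexed by $\mathbb Q$, with the same property. This is the Ehrenfeucht–Mostowski construction [M, §5.2].

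From the triple at $p$, keep the vector belonging to the colour of $p$. Let $K$ be the subfield generated by the coordinates of these vectors. The relation on a positive circuit is defined over $K$, so (H1) holds. Indiscernibility gives (H2). ∎

### 3.2 A degenerate limit

Call the positions before $\sqrt2$ *early* and those after it *late*. A finite set has *pattern* $A|B$ if its early part spells $A$ and its late part spells $B$. Let $\Gamma$ be the group of symmetries preserving the set of early positions. It is transitive on the sets of any given pattern.

**Proposition 3.2.** *After possibly reversing the order of $\mathbb Q$, there are an $(N-1)$-dimensional space $E$ over an ordered field and nonzero vectors $\bar v_p\in E$ with the following properties. Here "circuit" means a positive circuit of the $\bar v_p$.*

- **(R1)** *Each $\sigma\in\Gamma$ induces a semilinear automorphism of $E$, over an order-preserving field automorphism, that sends each $\bar v_p$ to a positive multiple of $\bar v_{\sigma p}$.*
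- **(R2)** *Some early set of size $N$ is a circuit.*
- **(R3)** *Every set spelling a reduced word for $w_0$ contains a circuit.*
- **(R4)** *Every circuit spells a reduced word.*
- **(R5)** *Some circuit has fewer than $N$ elements.*

*Proof.* Fix a reduced word $\mathbf i$ for $w_0$, and call a set spelling $\mathbf i$ an *occurrence*. For an occurrence $J$, let $x_1(J),\dots,x_N(J)>0$ be the coefficients of its relation, normalized to have sum $1$.

A *slide* is a pair $J,J'$ of occurrences in which $J'$ is obtained by increasing only the $h$-th element of $J$, for some $h$. For $a,b\ne h$, put
$$g_{ab}(J,J')=\frac{x_a(J')\,x_b(J)}{x_b(J')\,x_a(J)}.$$
These ratios are unchanged by positive rescaling of the vectors, and $g_{ba}=g_{ab}^{-1}$.

A *block* is a set spelling $\mathbf i$ with every letter doubled. For a block $X$, consider the slides whose two occurrences each take one element from each of the $N$ pairs of $X$. Let $G(X)\ge1$ be the largest of their ratios $g_{ab}$. Every slide arises from some block, and every early slide from an early block.

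By (H2), the maximum is attained at the same relative place in all blocks. Hence there are $h,a,b$ such that, for every slide of the $h$-th element, $g_{ab}(J,J')=G(X)$ for a suitable block $X$.

*Growth.* By (H2), either $G\le2$ on all blocks or $G>2$ on all blocks. In the second case we claim that, after possibly reversing the order,
$$G(X')>G(X)^n\quad\text{for all }n,\text{ whenever }X\text{ lies entirely before }X'.\tag{1}$$

If this fails for both orders, (H2) gives an $n$ such that $G(X)\le G(X')^n$ whenever one of the two blocks lies entirely before the other. Passing through a third block gives $G(X)\le G(X')^{n^2}$ for all pairs of blocks. Now slide the $h$-th element $M=n^2+1$ times in succession. Then
$$g_{ab}(J_0,J_M)=\prod_{i=1}^M g_{ab}(J_{i-1},J_i).$$
If $\gamma>2$ is the smallest factor, we get $\gamma^M\le\gamma^{n^2}$, a contradiction.

Reversing the order, and reversing $\mathbf i$ with it, preserves $G$, (H1) and (H2), since $w_0^{-1}=w_0$. So we may assume (1) when $G>2$.

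*Construction.* Put
$$\mathcal O=\{x\in K:\ |x|\le(2G(X))^n\text{ for some early block }X\text{ and some }n\}.$$
This is a $\Gamma$-invariant convex subring of $K$. It is therefore a valuation ring, its maximal ideal $\mathfrak m$ is convex, and $\mathcal O/\mathfrak m$ is an ordered field.

For an early occurrence $J=\{p_1<\dots<p_N\}$, let
$$\Lambda(J)=\sum_a\mathcal O\,x_a(J)v_{p_a}.$$
The generators sum to zero, and any $N-1$ of them form a basis. For an early slide all ratios $g_{ab}$ are units. Omitting the $h$-th generator then shows that $\Lambda(J')$ is a scalar multiple of $\Lambda(J)$.

Any two early occurrences are connected by early slides, through an occurrence lying before both. So all the $\Lambda(J)$ are positive multiples of one lattice $\Lambda$.

Let $\hat v_p$ be a positive multiple of $v_p$ lying in $\Lambda\setminus\mathfrak m\Lambda$. Let $\bar v_p$ be its image in $E=\Lambda/\mathfrak m\Lambda$.

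*(R1).* For $\sigma\in\Gamma$ we have $\sigma\Lambda=\kappa\Lambda$ with $\kappa>0$. The map $\kappa^{-1}\sigma$ induces the required automorphism.

*(R2).* By the description of $\Lambda(J)$, every early occurrence is a circuit.

*(R3).* Scale the positive relation among the $\hat v_p$ so that its largest coefficient is $1$, and reduce modulo $\mathfrak m$.

*(R4).* Let $Z$ be a circuit, and choose an early occurrence $J$ before $Z$. Lift the coefficients of the relation on $Z$ to positive units $y_p$. Then $-\sum y_p\hat v_p$ is a combination of the $\hat v_j$, $j\in J$, with coefficients in $\mathfrak m$. Adding a multiple of the relation on $J$ makes these coefficients nonnegative while keeping them in $\mathfrak m$.

Decompose the resulting nonnegative relation on $J\cup Z$ into relations on positive circuits over $K$. By convexity, each summand has coefficients in $\mathcal O$, and its coefficients on $J$ lie in $\mathfrak m$. Some summand has nonzero reduction. That reduction is supported in $Z$, and hence on all of $Z$. By (H1), $Z$ spells a suffix of a reduced word for $w_0$.

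*(R5).* Suppose first that $G>2$. If all circuits had size $N$, every relation used in the proof of (R3) would have only unit coefficients. All ratios $g_{ab}$ would then be units. But (1) gives $G(X')\notin\mathcal O$ for a late block $X'$.

Now suppose that $G\le2$. Then $\mathcal O$ consists of the elements bounded by integers. Fix an early occurrence $J$. Write each late $v_p$ in the basis formed by $N-1$ generators of $\Lambda(J)$, and rescale it to have maximum norm $1$.

Two late positions of the same colour are related by a symmetry fixing $J$. Their normalized coordinates therefore compare in the same way with all rational numbers, and so have the same residues. Thus the late $\bar v_p$ span a space of dimension at most $3$. By (R3), there is a circuit of size at most $4<N$. ∎

### 3.3 The limit cannot exist

From now on we use only (R1)–(R5). Let $V_s$ and $V'_s$ be the spans of the early and the late vectors of colour $s$, respectively. By (R1), the rank and the positive dependence of a set depend only on its pattern. The same holds modulo any sum of the spaces $V_s$ and $V'_s$.

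**Lemma 3.3.**

1. *The span of a circuit is the sum of the $V_s$ for its early colours and the $V'_s$ for its late colours.*
2. *$V_s+V_t=E$ whenever $s\ne t$.*
3. *A circuit with at least two early elements has size $N$ and spells a reduced word for $w_0$.*
4. *Let $C$ be a circuit with span $U$. If $F$ is disjoint from $C$ and is a positive circuit modulo $U$, then $F\cup C'$ is a circuit for some $C'\subsetneq C$.*

*Proof.* (1) Replacing an element $p$ of a circuit $C$ by a nearby position of the same colour gives another circuit. So all nearby vectors of that colour lie in the span of $C\setminus\{p\}$. They span the whole of $V_s$ or $V'_s$, because a basis of that space has a copy with the same pattern near $p$.

(2) Suppose that $E/(V_s+V_t)\ne0$. By (R2), the early vectors of the third colour are nonzero in this quotient and contain a positive circuit, say of size $k\ge2$. Then any $k$ of them form a positive circuit. So any $k+1$ of them have rank $k-1$. Their nonnegative relations form a two-dimensional pointed cone with $k+1\ge3$ extreme rays, which is impossible.

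(3) By (R4), the circuit has two different early colours. By (1) and (2) it spans $E$, so it has size $N$. Now apply (R4).

(4) The positive combination of $F$ that vanishes modulo $U$ lies in $U$. Write its negative as a combination of $C$. Adding a multiple of the relation on $C$, we can make all coefficients nonnegative and at least one zero. Let $C'$ be the support. Since $C'$ is independent and lies in $U$, the resulting positive relation on $F\cup C'$ is unique up to scale. ∎

**Lemma 3.4.** *Let $C$ be a circuit of size less than $N$ with pattern $a|B$, where $a\in S$. Let $U$ be its span, and write $S=\{a,s,t\}$. Among the early positions of colours $s,t$, every positive circuit modulo $U$ has size $N-|B|$. Moreover,*
$$N-|B|\le m_{st}\qquad\text{and}\qquad|B|>m.$$

*Proof.* We have $V_a\subseteq U\ne E$. By Lemma 3.3(2), the early vectors of colours $s,t$ are nonzero modulo $U$. By (R2), they contain a positive circuit modulo $U$.

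Let $F$ be any such positive circuit. Keeping its pattern, we may move it after the early element of $C$. Since $\dim U=|B|$, we have $2\le|F|\le N-|B|$.

By Lemma 3.3(3) and (4), some $F\cup C'$ with $C'\subsetneq C$ spells a reduced word for $w_0$. Since $|C'|\le|B|$, this forces $|F|=N-|B|$ and $|C'|=|B|$. The set $F$ spells a factor of this reduced word, so $|F|\le m_{st}$.

Thus $|B|\ge N-m$, which exceeds $m$ in types $B_3$ and $H_3$.

In type $A_3$ we must exclude $|B|=3$. In that case we may number the diagram so that $a=3$ and $F$ spells $121$ or $212$. The letter following $F$ in the reduced word must be $3$. But $B$ does not begin with $3$, since $3B$ is reduced. Hence $C'$ omits the first letter of $B$, and $B=b3b'$ with $b,b'\in\{1,2\}$. Reducedness of $3b3b'$ forces $b=2$ and $b'=1$. Then $F$ is followed by $31\equiv13$, and the word is not reduced. ∎

Let $r$ be the least size of a circuit. By (R5), $2\le r<N$.

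**Lemma 3.5.** *Every circuit of size $r$ is late.*

*Proof.* Otherwise some circuit of size $r$ has pattern $a|B$ with $a\in S$, by Lemma 3.3(3). Use the notation of Lemma 3.4. Since $B$ is reduced and longer than $m$, it contains all three colours. So all late vectors lie in $U$.

Name $s,t$ so that $m_{as}\ge3$, and let $d=sts\cdots$ have $N-r$ letters. It is reduced, since $N-r+1\le m_{st}$. Choose a word $B_1$ such that $adB_1$ is a reduced word for $w_0$. Then $|B_1|=r-1$.

A set with pattern $ad|B_1$ contains a circuit $Z$. By Lemma 3.4, the positions of $d$ are too few to be positively dependent modulo $U$. All its other vectors lie in $U$, so $Z$ avoids the positions of $d$. By minimality of $r$, the circuit $Z$ has pattern $a|B_1$.

Thus $aB_1$ is reduced, of length $r$. But its product is $(ada)^{-1}w_0$, which has length $r-2$ by Lemma 2.2. ∎

Fix a circuit $C$ of size $r$, with span $U$. Put $T=\{s:V'_s\subseteq U\}$, and let $\mathcal X$ be the set of late circuits with all colours in $T$. Then $C\in\mathcal X$. Since $\dim U=r-1$, every member of $\mathcal X$ has size $r$ and spans $U$. Lemma 3.3(4) gives the following exchange property.

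- **(E)** If $C_1\in\mathcal X$ and $p\notin C_1$ is late with colour in $T$, then replacing a suitable element of $C_1$ by $p$ gives a member of $\mathcal X$.

For $C_1\in\mathcal X$, let $\mathcal L(C_1)$ be the set of products of the reduced words obtained by deleting one position from $C_1$.

**Lemma 3.6.** *The set $\mathcal L(C_1)$ is the same for all $C_1\in\mathcal X$.*

*Proof.* Let $C'_1\subset C_1$ spell a reduced word of length $r-1$. Choose an early set $A$ such that $A\cup C'_1$ spells a reduced word for $w_0$. A circuit in this set with at most one early element would contradict the minimality of $r$ or Lemma 3.5. By (R3) and Lemma 3.3(3), the whole set is a circuit.

Since $C'_1$ is a basis of $U$, the set $A$ is a positive circuit modulo $U$. Let $C_2\in\mathcal X$. By Lemma 3.3(3) and (4), some $A\cup C'_2$ with $C'_2\subsetneq C_2$ spells a reduced word for $w_0$. So $C'_1$ and $C'_2$ spell reduced words for the same element. ∎

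**Lemma 3.7.** *$|T|=2$.*

*Proof.* Deleting the first or the last letter of a reduced word leaves it reduced. So the colours of $C_1\in\mathcal X$ are exactly the generators occurring in elements of $\mathcal L(C_1)$. By Lemma 3.6 and (E), every member of $\mathcal X$ uses all colours of $T$. Also $|T|\ge2$, since $C$ spells a reduced word of length at least two.

Suppose that $T=S$. Let $C_1\in\mathcal X$ spell $t_1\cdots t_r$, with product $w_1$. Since $r<N$, there is some $t\notin D(w_1)$. Apply (E) to a position of colour $t$ after $C_1$. This gives $C_2\in\mathcal X$, whose product $w_2$ has descent $t$.

The element $t_2\cdots t_r$ lies in $\mathcal L(C_1)=\mathcal L(C_2)$, and $t$ is not a descent of it. By the lifting property [BB, Proposition 2.2.7], $w_2=t_2\cdots t_rt$. Different deletions from a reduced word have different products, so $C_2$ spells $t_2\cdots t_rt$.

Moreover, $t_r\notin D(w_2)$. Otherwise the lifting property, applied to $t_1\cdots t_{r-1}\in\mathcal L(C_2)$, would give $w_2=w_1$.

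We can therefore repeat the step, appending $t_r$, then $t$, then $t_r$, and so on. After $r$ steps we obtain a member of $\mathcal X$ with only two colours. This contradicts $T=S$. ∎

*End of the proof of Theorem B.* Let $u$ be the colour outside $T$. The circuit $C$ spells a reduced word using both colours of $T$, so $r\le m$. Delete its first or last position so that the remaining set $C'$ contains a colour not commuting with $u$. This is possible because the Coxeter diagram is connected.

Choose a position $p$ of colour $u$ after $C$. Then $C'\cup\{p\}$ spells a reduced word. It is linearly independent, since $\bar v_p\notin U$. Choose an early set $A$ such that $A\cup C'\cup\{p\}$ spells a reduced word for $w_0$.

This set contains a circuit, which must meet $A$. If the circuit had exactly one early element, it would have at most $m$ late elements and size at most $m+1<N$, contradicting Lemma 3.4. So the whole set is a circuit. Hence $A\cup\{p\}$ is a positive circuit modulo $U$.

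Now take a set $C_2$ after $p$ with the same pattern as $C$. It is a circuit spanning $U$. By Lemma 3.3(3) and (4), some $A\cup\{p\}\cup C''$ with $C''\subsetneq C_2$ also spells a reduced word for $w_0$.

Let $d'$ and $d''$ be the products of $C'$ and $C''$. Both have length $r-1$, and $d'u=ud''$. So $\ell(ud'u)=\ell(d')$, contradicting Lemma 2.2. ∎

*Proof of Corollary C.* The $k$-th multi-cluster complex is $\Delta(c^k\mathbf w_0(c))$, where $c$ is a Coxeter word and $\mathbf w_0(c)$ is a particular reduced word for $w_0$. In type $A_{n-2k-1}$ it is $\Delta_{n,k}$ [CLS].

Choose a connected subdiagram $I=\{s_1,s_2,s_3\}$. It has type $A_3$, $B_3$ or $H_3$; let $w_I$ be its longest element. The word $c^k$ contains $(s_1s_2s_3)^{\lfloor k/3\rfloor}$, and $\mathbf w_0(c)$ contains a reduced word for $w_Iw_0$. By (S2) and (S3), for large $k$ the multi-cluster complex has $\Delta((s_1s_2s_3)^{\lfloor k/3\rfloor})$ as a link. Apply Theorem B. The cases $n\le2k+3$ have rank at most two. ∎

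## 4. Proof of Theorem D

By (S2), we may enlarge $X$ and assume that it is alternating of length at least $m$. Put $N=\ell(\delta(ARB))$.

Deleting an interior letter of $R$ leaves a word with Demazure product $r_1\cdots r_{m-2}$. By hypothesis, the $m-2$ interior positions of $R$ are therefore not vertices of $\Delta(ARB)$.

Carry out the construction in Lemma 2.1 for $ARB$, omitting these coordinates. We obtain a subspace $L'$ of codimension $N-1-(m-2)$ in the space of vectors
$$y=(y_A,\xi,\eta,y_B),$$
where $\xi$ and $\eta$ belong to the first and last positions of $R$. Write $|y|$ for the coordinate sum. The space $L'$ contains a strictly positive vector $y^0=(y^0_A,\xi^0,\eta^0,y^0_B)$ with $|y^0|=1$. By compactness there is $\varepsilon>0$ with the following property.

- **(K)** If $y\in L'$ is nonnegative and $|y|=1$, then the positions with coordinate greater than $2\varepsilon$, together with the interior of $R$, form a sufficient set.

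Number the positions of $X$ by $1,2,\dots$. Put $e_j=1$ if the $j$-th letter is $r_{m-1}$, and $e_j=-1$ otherwise. For $x\in\mathbb R^{|X|}$ and $\lambda\ge0$, define
$$\mu_i(x)=\sum_je_jj^ix_j,\qquad P_\lambda=\{x\ge0:\ \mu_i(x)=0\text{ for }0\le i<m-3,\ \ \mu_{m-3}(x)=\lambda\}.$$

By the Vandermonde determinant, for $\lambda>0$ the vertices of $P_\lambda=\lambda P_1$ are supported exactly on the subwords $r_2\cdots r_{m-1}$. Likewise, the extreme rays of the recession cone $P_0$ are supported exactly on the alternating subwords of length $m-1$. Call such a ray of the *first kind* if its support spells $r_1\cdots r_{m-1}$, and of the *second kind* if it spells $r_2\cdots r_m$. Both kinds occur.

For a parameter $\tau>0$, put
$$\xi(x)=\sum_{e_j=1}\tau^jx_j,\qquad\eta(x)=\sum_{e_j=-1}\tau^jx_j.$$
As $\tau\to\infty$, the last position in the support dominates. So $\eta/\xi\to0$ on each ray of the first kind, and $\xi/\eta\to0$ on each ray of the second kind.

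Fix $\tau$ so large that these ratios are below $\varepsilon$ and $(\xi^0,\eta^0)$ lies in the interior of the image of $P_0$ under $(\xi,\eta)$. Then fix $\lambda>0$ so small that $\xi,\eta\le\varepsilon$ at all vertices of $P_\lambda$, and $(\xi^0,\eta^0)$ lies in the image of $P_\lambda$.

Let $L$ be the space of vectors $(y_A,x,y_B)$ such that, with $y=(y_A,\xi(x),\eta(x),y_B)$,
$$y\in L',\qquad\mu_i(x)=0\quad(0\le i<m-3),\qquad\mu_{m-3}(x)=\lambda|y|.$$
It has codimension at most $N-1$, and it contains a nonnegative vector lying over $y^0$.

Take any nonzero nonnegative vector in $L$, scaled so that $|y|=1$. Then $x\in P_\lambda$. So $x$ is a convex combination of vertices plus a sum of vectors on extreme rays, all supported inside the support of $x$. We draw four conclusions about the subword supporting $x$.

- It contains $r_2\cdots r_{m-1}$.
- If $\xi(x)>2\varepsilon$, it contains $r_1\cdots r_{m-1}$. Indeed, without a ray of the first kind we would have $\xi(x)\le\varepsilon+\varepsilon\eta(x)\le2\varepsilon$.
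- If $\eta(x)>2\varepsilon$, it contains $r_2\cdots r_m$, for the same reason.
- If both inequalities hold, its Demazure product is therefore $w_{st}$.

In every case, its Demazure product is at least that of the subword of $R$ selected in (K). By monotonicity, the support of $(y_A,x,y_B)$ is sufficient. Lemma 2.1 completes the proof. ∎

## 5. Proof of Theorem A

Theorem B proves the "only if" direction, since $\Delta(Q)$ does not change when $W$ is replaced by a standard parabolic subgroup containing the letters of $Q$. For the converse, the hypothesis says:

- **(∗)** Any three generators forming a connected subdiagram generate an infinite group.

In particular, if such a subdiagram is a path with one label $3$, its other label is at least $6$.

### 5.1 Suffixes and descents

Let $\operatorname{Inv}(w)$ be the set of positive roots that $w$ makes negative. Write $w\succeq z$ if some reduced word for $w$ ends with a reduced word for $z$. Equivalently, $\operatorname{Inv}(z)\subseteq\operatorname{Inv}(w)$. We use four standard facts.

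- **(I1)** $D(w)$ generates a finite group. If $s,t\in D(w)$ are distinct, then $w\succeq w_{st}$.
- **(I2)** $(\beta,\gamma)>-1$ for all $\beta,\gamma\in\operatorname{Inv}(w)$. Otherwise the cone they span would contain infinitely many roots, all in $\operatorname{Inv}(w)$.
- **(I3)** If $w\succeq z$, and $u\in D(w)$ does not occur in $z$, then $wu\succeq z$. Indeed, $u\gamma\in\gamma+\mathbb R_{\ge0}\alpha_u$ for $\gamma\in\operatorname{Inv}(z)$.
- **(I4)** If $m_{tu}=2$, then $t\in D(w)$ if and only if $t\in D(wu)$.

If $m_{st}<\infty$, the inversions of an alternating element $\cdots st$ of length $k$ are
$$\gamma_i=[i]\alpha_t+[i-1]\alpha_s\quad(1\le i\le k),\qquad[i]=\frac{\sin(i\pi/m_{st})}{\sin(\pi/m_{st})}.$$
Here $[2]=2c_{st}$, and $[3]\ge2$ when $m_{st}\ge6$.

**Lemma 5.1.** *Let $3\le m_{st}<\infty$. Suppose that $w$ has an alternating suffix $\cdots st$ of length $k\ge2$, and let $u\in D(w)\setminus\{s,t\}$.*

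1. *If $m_{tu}\ge3$, then $m_{su}=2$, $m_{tu}=3$, $m_{st}\ge6$ and $k=2$.*
2. *If $k\ge4$, then $u$ commutes with $s$ and $t$.*

*Proof.* (1) Applying (I2) to $\alpha_u$ and $\gamma_2$ gives $2c_{st}c_{tu}+c_{su}<1$. So $m_{su}=2$, and one of $m_{st},m_{tu}$ equals $3$. By (∗), the other is at least $6$.

If $m_{tu}=3$ and $k\ge3$, then $(\alpha_u,\gamma_3)=-[3]/2\le-1$, contradicting (I2).

If $m_{st}=3$, then $w\succeq w_{tu}$ gives $wtu\succeq tut$, and $s\in D(wtu)$ by (I4). This is the situation just excluded, with $s$ and $u$ interchanged.

(2) By (1), $u$ commutes with $t$, so $u\in D(wt)$. Apply (1) to $wt$, with $s$ and $t$ interchanged. ∎

Say that a word $Q$ *ends in* $s$ if $Q\equiv Q's$ for some $Q'$. In that case $s\in D(\delta(Q))$.

**Lemma 5.2.** *Let $3\le m_{st}<\infty$. Suppose that $Q_1$ ends in neither $s$ nor $t$, and that $\delta(Q_1)$ has an alternating suffix $z=\cdots st$ of length at least two. Write $Q_1\equiv PY$, where $Y$ is a longest possible word in letters $v$ with $m_{tv}=2$.*

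*Then $z=st$ and $m_{st}\ge6$. Moreover, $\delta(P)\succeq st$, and $\delta(P)$ has a descent $u$ with $m_{tu}=3$ and $m_{su}=2$.*

*Proof.* By (I3), $\delta(PY')\succeq z$ for every prefix $Y'$ of $Y$. Let $u$ be the last letter of $P$. Then $u\ne t$, because $Q_1$ does not end in $t$. By maximality of $Y$, we have $m_{tu}\ge3$. If $u\ne s$, Lemma 5.1(1) finishes the proof.

Suppose that $u=s$. Since $Q_1$ does not end in $s$, we can write $Y=Y'vY''$, where $v$ is the first letter not commuting with $s$. The element $w=\delta(PY')$ has descents $s,t$, by (I4). By (∗) and (I1), $v\notin D(w)$. Therefore $wv=\delta(PY'v)\succeq st$.

It follows that $wvt=wtv$ has descents $s$ and $v$. So $w\succeq w_{st}$ and $wtv\succeq w_{sv}$. The element $x=wts$ thus has alternating suffixes of lengths $m_{st}-2$ and $m_{sv}-2$, ending in $t$ and $v$ respectively.

By Lemma 5.1(2), both $m_{st}$ and $m_{sv}$ are at most $5$. By (∗), both are then at least $4$. So $t\alpha_s$ and $v\alpha_s$ lie in $\operatorname{Inv}(x)$. But
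$$(t\alpha_s,v\alpha_s)=1-2c_{st}^2-2c_{sv}^2\le-1,$$
contradicting (I2). ∎

### 5.2 Reducing the overlap

Let $3\le m_{st}<\infty$. An *$\{s,t\}$-splitting* of $Q$ is a factorization $Q\equiv Q_1Q_2$ in which $Q_2$ is a word in $s,t$, and $Q_1$ ends in neither letter. One always exists. Write $\delta(Q_1)=yz$, where $y$ is the shortest element of $\delta(Q)W_{\{s,t\}}$ and $z\in W_{\{s,t\}}$. We call $z$ the *overlap*.

By Lemma 5.2, the overlap has length at most two, and at most one if $m_{st}=3$.

**Lemma 5.3.** *Let $Q\equiv Q_1Q_2$ be an $\{a,b\}$-splitting with overlap $ab$, so that $\delta(Q_1)=yab$. There is a word $Q'_1$ with $\delta(Q'_1)=ya$ such that $Q$ is polytopal if $Q'_1\,b\,Q_2$ is.*

*Proof.* Write $Q_1\equiv PY$ as in Lemma 5.2, with $(s,t)=(a,b)$. Put $w=\delta(P)$. Then $w\succeq ab$, and $w$ has a descent $c$ with
$$m_{ab}\ge6,\qquad m_{bc}=3,\qquad m_{ac}=2.$$
The word $B=YQ_2$ does not contain $c$. Hence, for any word $P'$,
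$$\delta(P')\notin wW_{S\setminus\{c\}}\quad\Longrightarrow\quad\delta(P'B)\ne\delta(Q).\tag{2}$$

Take a $\{b,c\}$-splitting $P\equiv P_0X$, and write $w=y_0bcb$. Then $\delta(P_0)\in\{y_0,y_0b,y_0c\}$.

*Case 1: $\delta(P_0)\in\{y_0,y_0b\}$.* We have $\delta(P_0b)=y_0b=wbc\notin wW_{S\setminus\{c\}}$. By (2), Theorem D applies with $R=bcb$. So it suffices that
$$P_0\,bcb\,YQ_2\equiv(P_0\,bc\,Y)\,b\,Q_2$$
be polytopal.

Put $Q'_1=P_0\,bc\,Y$. Since $\delta(P_0bc)=wb$, fact (I4) shows that $b$ is not a descent of $\delta(Q'_1)$. Also $\delta(Q'_1b)=\delta(Q_1)=yab$. So $\delta(Q'_1)=ya$.

This argument applies to any word $P_0XB$ in which $X$ is a word in $b,c$, $\delta(P_0)\in\{y_0,y_0b\}$ and $\delta(P_0X)=w$.

*Case 2: $\delta(P_0)=y_0c$.* We reduce this to Case 1. Since $wb=y_0bc$ has descent $a$, the element $y_0b$ has descents $a$ and $b$. So $y_0b\succeq w_{ab}$.

Write $P_0=P_1a^k$ with $k\ge0$, where the last letter $u$ of $P_1$ is not $a$. Then $w_1=\delta(P_1)$ equals $y_0c$ or $y_0ac$. In both cases $w_1\succeq z'c$ for an alternating element $z'$ of length four in $a,b$.

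If $p\alpha_a+q\alpha_b\in\operatorname{Inv}(z')$, then $p\alpha_a+q\alpha_b+q\alpha_c\in\operatorname{Inv}(w_1)$. So each of $\alpha_a,\alpha_b,\alpha_c$ has coefficient at least $2$ in one of these inversions. If $u\notin\{b,c\}$, then (I2) forces $u$ to commute with $a,b,c$. Then $P$ ends in $u$, contradicting the maximality of $Y$. Also $u\ne c$, because $P_0$ does not end in $c$.

Hence $u=b$. As $b\notin D(y_0c)$, we conclude that $w_1=y_0ac$, that $k\ge1$, and that $b,c\in D(w_1)$.

Take a $\{b,c\}$-splitting $P_1\equiv P_2X'$, and write $w_1=y_2cbc$. The element $y_2c=y_0ab$ has descent $c$ and an alternating suffix $\cdots aba$ of length $m_{ab}-3$. Lemma 5.1(2) therefore forces $m_{ab}=6$.

We claim that $\delta(P_2)\ne y_2b$. Suppose otherwise. By (I3), $y_2\succeq aba$, so $\delta(P_2)\succeq abab$. By Lemma 5.2, $P_2$ ends in $a$ or $b$, and hence in $a$. Thus $y_2b\succeq w_{ab}$, and $y_2\succeq ababa$. Together with $y_2c\succeq aba$, this shows that
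$$\alpha_a+\sqrt3\,\alpha_b\qquad\text{and}\qquad2\alpha_a+\sqrt3\,\alpha_b+\sqrt3\,\alpha_c$$
are inversions of $y_2$. Their inner product is $-1$, contradicting (I2).

So $\delta(P_2)\in\{y_2,y_2c\}$, and $\delta(P_2c)=y_2c$, which has descent $a$. Also $\delta(cX)=cbc$, because $\delta(P_0X)=w$. Therefore
$$\delta(P_2\,c\,a^kX)=w_1=w\,cba\notin wW_{S\setminus\{c\}}.$$
By (2), Theorem D allows us to replace $X'$ by $cbc$. It thus suffices to treat
$$P_2\,cbc\,a^kXB\equiv(P_2\,cb\,a^k)(cX)B.$$
Since $y_2cb=y_0a$ and $k\ge1$, we have $\delta(P_2\,cb\,a^k)=y_0$. The argument of Case 1 now applies. ∎

### 5.3 The induction

We prove that every word $Q$ is polytopal, by induction on $\ell(\delta(Q))$. The empty word is polytopal.

Suppose first that the elements of $D(\delta(Q))$ commute pairwise. Let $s$ be the last letter of $Q$ that increases the Demazure product. All later letters lie in $D(\delta(Q))$. So $Q\equiv Q_1s^k$ with $k\ge1$, where $s\notin D(\delta(Q_1))$ by (I4). By induction and (S3), $Q$ is polytopal.

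Otherwise, choose non-commuting $s,t\in D(\delta(Q))$. Put $m=m_{st}<\infty$, and write $\delta(Q)=yw_{st}$. By Lemmas 5.2 and 5.3, and after interchanging $s,t$ if necessary, we may assume that
$$Q=Q_1Q_2,\qquad\delta(Q_1)\in\{y,ys\},$$
where $Q_2$ is a word in $s,t$.

Let $R=r_1\cdots r_m=sts\cdots$. The word $Q_1s$ has Demazure product $ys$, so it is polytopal by induction. Each further letter of $R$ increases the Demazure product, so $Q_1R$ is polytopal by (S3). Finally,
$$\delta(Q_1r_1\cdots r_{m-2})=y\,r_1\cdots r_{m-2}\ne yw_{st}=\delta(Q_1R).$$
By Theorem D, $Q$ is polytopal. This proves Theorem A. ∎

## References

- [BB] A. Björner and F. Brenti, *Combinatorics of Coxeter Groups*, Graduate Texts in Mathematics 231, Springer, 2005.
- [BCL] N. Bergeron, C. Ceballos and J.-P. Labbé, *Fan realizations of subword complexes and multi-associahedra via Gale duality*, arXiv:1404.7380.
- [BGS] L. Bossinger, M. Gorsky and J. Simental, *Torus actions on compactified braid varieties and polytopality of subword complexes*, arXiv:2609.12414.
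- [BM] B. Bukh and J. Matoušek, *Erdős–Szekeres-type statements: Ramsey function and decidability in dimension 1*, arXiv:1207.0705.
- [CLS] C. Ceballos, J.-P. Labbé and C. Stump, *Subword complexes, cluster complexes, and generalized multi-associahedra*, arXiv:1108.1776.
- [CRS] L. Crespo Ruiz and F. Santos, *Realizations of multiassociahedra via rigidity*, arXiv:2212.14265.
- [G] M. Gorsky, *Subword complexes and edge subdivisions*, arXiv:1305.5499; *Subword complexes and nil-Hecke moves*, arXiv:1311.3948.
- [KM] A. Knutson and E. Miller, *Subword complexes in Coxeter groups*, Adv. Math. 184 (2004), 161–176.
- [Li] Z. Li, *Polytopal realization of double root free subword complexes*, arXiv:2611.18518.
- [M] D. Marker, *Model Theory: An Introduction*, Graduate Texts in Mathematics 217, Springer, 2002.
- [P] A. Pór, *Universality of vector sequences and universality of Tverberg partitions*, preprint, 2018.
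- [PS] V. Pilaud and C. Stump, *Brick polytopes of spherical subword complexes and generalized associahedra*, arXiv:1111.3349.
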